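\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{framed}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{Def}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\RE}{\textsc{RoundEdge}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}

\title{Nearly Optimal Online Dependent Rounding for Bipartite Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An online dependent rounding scheme (ODRS) receives a fractional bipartite matching $\mathbf{x}$ one online node at a time, and must build an integral matching containing each edge $e$ with probability at least $\alpha x_e$. Naor, Srinivasan and Wajc (SODA'25) achieved $\alpha=0.652$ and proved that $\alpha\le 2\sqrt2-2\approx0.828$. The best ratio known is $0.68$, due to Harris, Li, Raju and Valieva (2026).

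We give an ODRS with ratio $0.82$, for matchings and $b$-matchings. If every online node has at most two neighbors, we obtain the optimal ratio $2\sqrt2-2$. For edge arrivals we obtain $3/4$, and we show that no ratio above $4/5$ is possible.

Our schemes store a run of a pipage-type martingale that ends at the current set of free nodes, and rewrite this run whenever they process an edge. This reduces online rounding to three scalar inequalities per edge.
\end{abstract}

\section{Introduction}

We study how much of a fractional bipartite matching survives when it must be rounded online. The offline nodes of a bipartite graph are present from the start. The online nodes arrive one by one, each with the fractions on its edges, and each must be matched or abandoned on arrival. Naor, Srinivasan and Wajc~\cite{NSW} isolated this problem and proposed the following measure of success.

\begin{Def}
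An \emph{online dependent rounding scheme} (ODRS) has \emph{rounding ratio} $\alpha$ if, for every fractional matching $\mathbf{x}$ revealed online, its output matching $\calM$ satisfies
\[
\Pr[e\in\calM]\ge\alpha\cdot x_e\qquad\forall e\in E.
\]
\end{Def}

The main theorem of~\cite{NSW} gives ratio $0.652$ for matchings and $0.646$ for $b$-matchings, and rules out any ratio above $2\sqrt2-2\approx0.828$. Harris, Li, Raju and Valieva~\cite{HLRV} raised the ratio for matchings to $0.68$. Pollner, Saberi and Wikum~\cite{PSW} attained $2\sqrt2-2$ when the online nodes arrive in just two batches. This left open whether a longer arrival sequence is much harder to round.

\paragraph{Our ODRSes.} We show that it is not: the loss relative to two batches is less than $0.009$.

\begin{framed}
\begin{thm}\label{thm:main}
There is an ODRS for bipartite matchings and $b$-matchings with rounding ratio $0.82$. It uses $O(|E|^2)$ operations on real numbers.
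\end{thm}
\end{framed}

We do not determine the optimal ratio in general. We do determine it for the class of inputs that contains the hard instance of~\cite{NSW}.

\begin{thm}\label{thm:two}
If every online node has at most two neighbors, then the optimal rounding ratio for matchings is exactly $2\sqrt2-2$.
\end{thm}

\subsection{Extensions and Applications}

\paragraph{Edge arrivals.} Our method also applies when edges arrive one at a time, in any order. Even there it beats the best ratio previously known for node arrivals.

\begin{thm}\label{thm:edge-arrivals}
Under edge arrivals, there is a bipartite matching ODRS with rounding ratio $3/4$, and there is none with rounding ratio above $4/5$.
\end{thm}

Together with Theorem~\ref{thm:main}, this shows that edge arrivals are strictly harder to round than node arrivals.

\paragraph{Edge coloring and stochastic matching.} In Section~\ref{sec:apps} we deduce that bipartite multigraphs of large maximum degree $\Delta$ can be edge-colored online with $1.22\Delta$ colors. We also approximate the optimal online policy for edge-weighted matching within $0.82$, over any number of stages.

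\subsection{Techniques}

In the scheme of~\cite{NSW}, offline nodes bid for the arriving node, and a bidder is spent even if it loses. This keeps the availabilities of offline nodes negatively associated, but it is wasteful. If losers simply stay available, however, then two nodes that lose to a common rival can become positively correlated. Positive correlation makes it likelier that a later arrival finds all its neighbors taken.

\paragraph{Storing a walk.} We maintain a more structured invariant. The indicator vector of the free nodes is the last point of a martingale that starts at a deterministic vector of \emph{budgets} and changes at most two coordinates per step, as in pipage rounding. The algorithm stores the realized run of this martingale. To process an edge, it replays the run and writes a new one that starts from lower budgets.

Suppose that the budgets of the edge's endpoints drop from $p,f$ to $p',f'$. We show that the edge can then be matched with probability at least
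\[
\min\{\,p-p',\ f-f',\ pf-p'f'\,\}.
\]
After this, designing an ODRS only requires choosing budgets.

\paragraph{Choosing budgets.} An offline node's budget is a fixed concave function of its remaining fractional degree. An arriving node first visits its low-budget neighbors, in a carefully randomized order, and then its high-budget neighbors. The analysis comes down to one inequality in one variable, which we verify by hand.

\subsection{Further related work}

Martingales that move two coordinates at a time underlie offline dependent rounding~\cite{Sri,GKPS}, which is closely related to the pipage rounding of Ageev and Sviridenko~\cite{AS}. Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ} and Harvey and Olver~\cite{HO} derived negative correlation and concentration from this structure alone. We borrow the structure. What we add is an online procedure for rewriting a stored run. Braverman et al.~\cite{BDPSW} apply such rounding to the free neighbors of each arriving node in Bayesian matching. Our concave budget function is a relative of the discounts and markups of~\cite{NSW}.

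Better ratios are known for restricted inputs. Buchbinder, Naor and Wajc~\cite{BNW} round certain fractional matchings with two neighbors per online node losslessly, and Blikstad et al.~\cite{BSVW} obtain ratio $1-o(1)$ when all fractions are $o(1)$. Online correlated selection~\cite{FHTZ} and correlated exponential clocks~\cite{HPYZ} are aimed at guarantees per offline node, whereas we need a guarantee per edge.

\section{Preliminaries}

\textbf{Problem Definition.} The graph has online nodes $t\in L$ and offline nodes $i\in R$. We write $V=L\cup R$ and let $E$ be the set of edges with positive fraction. The input is fixed in advance but unknown to the algorithm. Let $s_{i,t}:=\sum_{t'<t}x_{i,t'}$. Under edge arrivals, each edge reveals its fraction and which of its endpoints is in $L$.

For $b$-matchings we use the normal form of~\cite{NSW}: offline nodes have arbitrary integer capacities, and online nodes have capacity one. (There, an online node of larger capacity is replaced by unit-capacity copies.)

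Running times count operations on real numbers. These include tossing a biased coin, evaluating $\exp$ and $\ln$, and inverting the function $\Gamma$ of Section~\ref{sec:core}. We make no claim about bit complexity.

\subsection{Pipage walks}

Call $d\in\mathbb{R}^V$ \emph{admissible} if, after negating its coordinates in $L$, it has at most one positive and at most one negative coordinate. Thus two nodes on the same side may move in opposite directions, and two nodes on opposite sides may move in the same direction.

\begin{Def}
A \emph{pipage walk from $q\in[0,1]^V$} is a random sequence $(q^0,I^1,q^1,\dots,I^N,q^N)$ with $q^0=q$ and $q^N\in\{0,1\}^V$, such that for each $k$:
\begin{enumerate}
\item $I^k\subseteq[0,1]^V$ is a segment with admissible direction that contains $q^{k-1}$;
\item $q^k$ is an endpoint of $I^k$, and $\E[q^k\mid q^0,I^1,\dots,q^{k-1},I^k]=q^{k-1}$.
\end{enumerate}
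\end{Def}

A segment may be a single point, so shorter walks can be padded. The following is immediate from the tower property.

\begin{obs}\label{obs:mix}
A mixture of pipage walks from $q$ is a pipage walk from $q$. If $q=\theta q^++(1-\theta)q^-$, where $\theta\in[0,1]$ and $q^+-q^-$ is admissible, then one step to $q^\pm$ followed by a pipage walk from $q^\pm$ is a pipage walk from $q$.
\end{obs}

Our algorithms store a realization of a pipage walk from a \emph{deterministic} vector $q$, and we call $q_v$ the \emph{budget} of $v$. Let $X$ be the walk's last point. A node $v$ is \emph{free} if $X_v=1$. Free nodes are always unmatched, though an unmatched node need not be free. Nodes not yet seen have coordinate $1$ throughout the walk, and initially the walk has no steps.

\section{Rounding Matchings Online}

All our schemes are built from one subroutine, which we construct in Section~\ref{sec:edge}.

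\begin{Def}
A tuple $(p,f;p',f',y)$ is \emph{feasible} if $p,f\in[0,1]$, $\;p',f',y\ge0$, and
\begin{equation}\label{eq:feasible}
y\le p-p',\qquad y\le f-f',\qquad y\le pf-p'f'.
\end{equation}
\end{Def}

\begin{thm}\label{thm:edge}
Suppose the stored walk is an $N$-step pipage walk from $q$. Let $(i,t)$ be an edge and let $(q_t,q_i;p',f',y)$ be feasible. There is a procedure $\RE(i,t;p',f',y)$, using $O(N+1)$ operations, with the following properties.
\begin{enumerate}
\item It replaces the stored walk by an $(N+6)$-step pipage walk in which $t$ and $i$ have budgets $p'$ and $f'$, and all other budgets are unchanged.
\item The new last point $X'$ satisfies $X'\le X$.
\item It adds $(i,t)$ to $\calM$ exactly when $X_i=X_t=1$ and $X'_i=X'_t=0$, and this has probability at least $y$.
\end{enumerate}
\end{thm}

By the last two properties, $\calM$ remains a matching and free nodes remain unmatched. Integration gives a convenient test for feasibility.

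\begin{obs}\label{obs:path}
Let $p,f:[0,y]\to[0,1]$ be continuous, and differentiable on $(0,y)$. If each of $p$, $f$ and $pf$ decreases at rate at least one, then $(p(0),f(0);p(y),f(y),y)$ is feasible.
\end{obs}

\paragraph{Warm-up: ratio $3/4$, even for edge arrivals.} Let $D(r)=\sqrt r$ for $r\le1/4$ and $D(r)=r+1/4$ for $r\ge1/4$. Then $D(3/4)=1$ and $D'=\max\{1,1/(2D)\}$. We give a node of current fractional degree $s$ the budget $D(\frac34(1-s))$, and call $\RE$ on each arriving edge $e$ with $y=\frac34x_e$.

To check feasibility, decrease the arguments of both budgets at unit speed for time $y$. The budgets $p$ and $f$ decrease at rates $\max\{1,\frac1{2p}\}$ and $\max\{1,\frac1{2f}\}$. Their product decreases at rate
\[
f\max\{1,\tfrac1{2p}\}+p\max\{1,\tfrac1{2f}\}\ \ge\ 2\sqrt{\max\{p,\tfrac12\}\max\{f,\tfrac12\}}\ \ge\ 1,
\]
by the AM--GM inequality. Observation~\ref{obs:path} applies, and we obtain the first half of Theorem~\ref{thm:edge-arrivals}.

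\begin{lem}
Under edge arrivals there is an ODRS with rounding ratio $3/4$.
\end{lem}

\subsection{The improved ODRS: Overview and intuition}

When $p$ and $f$ are small, the third inequality in~\eqref{eq:feasible} forces some endpoint to lose more than $y$ of its budget. Under node arrivals we see all edges of $t$ at once. We can therefore choose the order of these edges, and which endpoint pays for each.

A low-budget neighbor is rarely free, so it should be visited while $t$ is still likely to be free. In a first phase we visit such neighbors and let them pay. Coming early in this phase is an advantage, which we share fairly by randomizing the order. In a second phase $t$ visits its high-budget neighbors and pays the excess itself. The higher the threshold between the two groups, the less the first phase can serve and the more the second can.

\subsection{The core of the improved ODRS}\label{sec:core}

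Fix
\[
\lambda=2.156,\qquad \alpha=\frac{1+\ln\lambda}{\lambda}>0.82,\qquad \tau=1-\frac1\lambda,\qquad r_0=\frac{\ln\lambda}{\lambda},
\]
and define
\[
F(r)=\begin{cases}1-e^{-\lambda r}&0\le r\le r_0,\\ r+1-\alpha&r\ge r_0.\end{cases}
\]
The function $F$ is concave, with $F(r_0)=\tau$, $F(\alpha)=1$ and
\begin{equation}\label{eq:F}
F'=\max\{1,\lambda(1-F)\}.
\end{equation}
Our invariant is that each offline node $i$ has budget $F(\alpha(1-s_{i,t}))$ when $t$ arrives.

Fix an arriving node $t$, whose budget is $1$. For each neighbor $i$ let
\[
y_i=\alpha x_{i,t},\qquad r_i=\alpha(1-s_{i,t}-x_{i,t}),\qquad f_i=F(r_i+y_i),\qquad f_i'=F(r_i).
\]
We must match $(i,t)$ with probability at least $y_i$ while lowering the budget of $i$ from $f_i$ to $f_i'$. Note that $Y:=\sum_iy_i\le\alpha$.

\paragraph{Splitting the demand.} The function $\Gamma(z)=(1-z)e^{\lambda z}$ increases on $[0,\tau]$ and decreases on $[\tau,1]$. Moreover $\Gamma(\alpha)=e\lambda(1-\alpha)>1=\Gamma(0)$. So for each $u\in[\tau,\alpha]$ there is a unique $\phi(u)\in(0,\tau]$ with
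\[
\Gamma(\phi(u))=\Gamma(u),
\]
and $\phi(\cdot)$ is continuous and decreasing. The next lemma divides each $y_i$ into a first-phase part $h_i$ and a second-phase part $\ell_i$.

\begin{lem}\label{lem:split}
We can write $y_i=h_i+\ell_i$ with $h_i,\ell_i\ge0$, both positive for at most one $i$, so that $u:=\sum_ih_i$ satisfies:
\begin{enumerate}
\item[(a)] if $u>\tau$, then $f_i'\le\phi(u)$ whenever $h_i>0$;
\item[(b)] if $u<Y$, then $u\ge\tau$, and $f_i'\ge\phi(u)$ whenever $\ell_i>0$.
\end{enumerate}
\end{lem}
\begin{proof}
If $Y\le\tau$, take $h_i=y_i$. Otherwise sort the neighbors by increasing $f_i'$, and partition $(0,Y]$ into consecutive right-closed intervals of lengths $y_i$. Let $\psi$ equal $f_i'$ on the interval of $i$. Then $\psi$ is nondecreasing and left-continuous.

Let $u$ be the largest $v\in(\tau,Y]$ with $\psi(v)\le\phi(v)$, or $u=\tau$ if there is none. Let $h_i$ be the length of the part of $i$'s interval inside $(0,u]$. Then (a) holds. For (b), we have $\psi(v)>\phi(v)$ for all $v\in(u,Y]$, and we let $v$ decrease to $u$.
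\end{proof}

\paragraph{The first phase.} We assign to the nodes with $h_i>0$ disjoint subintervals of $[0,u]$, of lengths $h_i$, and visit them from left to right. The budget of $t$ follows a curve $P$ that does not depend on the order.

\begin{lem}\label{lem:profile}
There is a convex decreasing function $P$ on $[0,u]$, with $P(0)=1$ and $P(u)=1-u$, such that for every $i$ with $h_i>0$ and every $\xi\in[0,u-h_i]$, the following tuple is feasible:
\[
\big(P(\xi),\,f_i;\ P(\xi+h_i),\,f_i'+\ell_i,\ P(\xi)-P(\xi+h_i)\big).
\]
\end{lem}
\begin{proof}
Let $g_i=f_i'+\ell_i$. Since $F'\ge1$, we have $f_i-g_i\ge F(r_i+h_i)-F(r_i)$ and $g_i\le F(r_i+\ell_i)$. The latter, together with $F'\ge\lambda(1-F)$, gives $1-f_i\le e^{-\lambda h_i}(1-g_i)$.

The first inequality of~\eqref{eq:feasible} holds with equality, so the third reads $P(\xi)(1-f_i)\le P(\xi+h_i)(1-g_i)$. It therefore suffices to ensure that
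\begin{equation}\label{eq:P}
-P'\le\lambda P\qquad\text{and}\qquad P(\xi)-P(\xi+h_i)\le F(r_i+h_i)-F(r_i).
\end{equation}
If $u\le\tau$, then $P(\xi)=1-\xi$ does so.

Suppose $u>\tau$. Let $\phi=\phi(u)$, $\rho=F^{-1}(\phi)\le r_0$ and $\xi^*=r_0-\rho+\phi$. As $F'\ge1$, we have $r_0-\rho\le\tau-\phi$, so $\xi^*\le\tau<u$. Define
\[
P(\xi)=\begin{cases}1+\phi-F(\rho+\xi)&0\le\xi\le\xi^*,\\ \Gamma(\phi)\,e^{-\lambda\xi}&\xi^*\le\xi\le u.\end{cases}
\]
Using $F(r_0+\phi)=\tau+\phi$ and $e^{-\lambda\rho}=1-\phi$, both pieces have value $1/\lambda$ and slope $-1$ at $\xi^*$. So $P$ is convex and decreasing. Also $P(0)=1$ and $P(u)=\Gamma(u)e^{-\lambda u}=1-u$.

On the first piece $P\ge1/\lambda$ and $P\ge1-F(\rho+\xi)$, so $\lambda P\ge F'(\rho+\xi)$ by~\eqref{eq:F}. On the second piece $\lambda P\le1\le F'(\rho+\xi)$. Hence
\[
-P'(\xi)=\min\{F'(\rho+\xi),\lambda P(\xi)\}.
\]
Lemma~\ref{lem:split}(a) gives $r_i\le\rho$, and so~\eqref{eq:P} follows from the concavity of $F$.
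\end{proof}

Call $P(\xi)-P(\xi')$ the \emph{drop} of the interval $[\xi,\xi']$. A node is matched with probability at least the drop of its interval. We can make the expected drops proportional to the $h_i$.

\begin{lem}\label{lem:order}
Let $P$ be convex on an interval $J$ with drop $\delta$, and let $h_1,\dots,h_n>0$ sum to $|J|$. In $O(n)$ operations we can randomly partition $J$ into intervals of lengths $h_1,\dots,h_n$, so that the $i$-th has expected drop $\delta h_i/|J|$.
\end{lem}
\begin{proof}
Use induction on $n$; the case $n=1$ is trivial. By convexity, the first interval has drop at least $\delta h_1/|J|$ if placed at the left end of $J$, and at most this if placed at the right end. Choose between these placements at random so that its expected drop is exactly $\delta h_1/|J|$. The rest of $J$ is then an interval of length $|J|-h_1$ with expected drop $\delta(|J|-h_1)/|J|$. Recurse on it.
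\end{proof}

\paragraph{The second phase.} This phase is needed only if $u<Y$. Then $t$ starts it with budget $1-u\le1/\lambda$. Let $\phi=\phi(u)$ and
\[
C(p)=\frac{\phi\,p}{1-kp/2},\qquad\text{where } k=\min\{2,\lambda(1-\phi)\}.
\]
The function $C$ is increasing on $[0,1/\lambda]$. The next lemma shows that budget $p$ suffices to serve demand $C(p)$.

\begin{lem}\label{lem:second}
Let $p\le1/\lambda$, and let $i$ satisfy $0<\ell_i\le C(p)$.
\begin{enumerate}
\item[(a)] If $h_i=0$, then $(p,f_i;\,C^{-1}(C(p)-y_i),f_i',y_i)$ is feasible.
\item[(b)] If $h_i>0$, then $(p,f_i'+\ell_i;\,0,f_i',\ell_i)$ is feasible.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:split}(b), $f_i'\ge\phi$. For (a), consider the paths $p(z)=C^{-1}(C(p)-z)$ and $f(z)=F(r_i+y_i-z)\ge\phi$ for $z\in[0,y_i]$. Along them $\lambda p\le1$, and
\[
-\frac{dp}{dz}=\frac{(1-kp/2)^2}{\phi}\ge\frac{1-\lambda(1-\phi)p}{\phi}=\lambda p+\frac{1-\lambda p}{\phi}\ge1.
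\]
By~\eqref{eq:F}, $f$ decreases at rate at least $\max\{1,\lambda(1-f)\}$. Therefore
\[
-\frac{d(pf)}{dz}\ge f\Big(\lambda p+\frac{1-\lambda p}{\phi}\Big)+\lambda p(1-f)=\lambda p+(1-\lambda p)\frac f\phi\ge1,
\]
and Observation~\ref{obs:path} applies.

For (b), $k\le2$ gives $\ell_i\le C(p)\le f_i'p/(1-p)$. Hence $\ell_i\le p(f_i'+\ell_i)\le p$, which is all that~\eqref{eq:feasible} requires.
\end{proof}

It remains to check that the second phase can serve whatever the first leaves. This is what dictates our value of $\lambda$. The proof is in Appendix~\ref{app:capacity}.

\begin{lem}\label{lem:capacity}
For every $u\in[\tau,\alpha]$, the corresponding function $C$ satisfies $C(1-u)\ge\alpha-u$.
\end{lem}

\subsection{The improved ODRS}

Algorithm~\ref{alg:main} combines the two phases.

\begin{algorithm}[h]
\caption{Processing online node $t$}\label{alg:main}
\begin{algorithmic}[1]
\State Compute $y_i$, $f_i$, $f_i'$, and then $h_i$, $\ell_i$, $u$ as in Lemma~\ref{lem:split}
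\State Partition $[0,u]$ into intervals $[\xi_i,\xi_i+h_i]$ by Lemma~\ref{lem:order}, using fresh randomness
\For{each $i$ with $h_i>0$, by increasing $\xi_i$} \Comment{First phase}
  \State $\RE\big(i,t;\,P(\xi_i+h_i),\,f_i'+\ell_i,\,P(\xi_i)-P(\xi_i+h_i)\big)$
\EndFor
\State $p\gets1-u$
\For{each $i$ with $h_i=0$} \Comment{Second phase}
  \State $p\gets C^{-1}(C(p)-y_i)$
  \State $\RE(i,t;\,p,f_i',y_i)$
\EndFor
\If{some $j$ has $h_j>0$ and $\ell_j>0$}
  \State $\RE(j,t;\,0,f_j',\ell_j)$
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The invariant holds initially, since $F(\alpha)=1$. Suppose it holds when $t$ arrives.

The partition is independent of the stored walk, so we may condition on it. All first-phase calls are then feasible by Lemma~\ref{lem:profile}. For every partition, the phase ends with the same budgets: $1-u$ for $t$, and $f_i'+\ell_i$ for each visited $i$. By Observation~\ref{obs:mix}, the stored walk is a pipage walk from these budgets without the conditioning as well. The drop of $[0,u]$ is $u$. So by Lemma~\ref{lem:order} and Theorem~\ref{thm:edge}, edge $(i,t)$ is matched in this phase with probability at least $h_i$.

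If there is a second phase, then $C(1-u)\ge Y-u=\sum_i\ell_i$ by Lemma~\ref{lem:capacity}. Hence $C(p)$ is always at least the demand still to be served, and all calls are feasible by Lemma~\ref{lem:second}. This phase matches $(i,t)$ with probability at least $\ell_i$.

Node $t$ is matched at most once, so $\Pr[(i,t)\in\calM]\ge h_i+\ell_i=\alpha x_{i,t}$. Every neighbor ends with budget $f_i'$, which restores the invariant. Overall there are at most $2|E|$ calls to $\RE$, each on a walk of $O(|E|)$ steps.

For $b$-matchings, replace each offline node $i$ by $b_i$ copies of capacity one, and fill these copies in order as fractions arrive. This yields a fractional matching in which each $x_{i,t}$ is divided among at most two copies of $i$. Since $t$ is matched at most once, their matching probabilities add up, to at least $\alpha x_{i,t}$.
\end{proof}

\subsection{The optimal ODRS for two neighbors}

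With two neighbors, no offline budget needs to be wasted, provided that we randomize the target budgets.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
In~\cite[Section~6]{NSW} it is shown that no ODRS exceeds $\alpha^*:=2\sqrt2-2$, already on inputs where every online node has two neighbors and all fractions are $1/2$. To attain $\alpha^*$, we maintain the budgets $1-\alpha^*s_{i,t}$.

Let $t$ have neighbors $1$ and $2$, adding a dummy if needed. Let $f_1,f_2$ be their budgets, $y_j=\alpha^*x_{j,t}\le f_j$, and $x=x_{1,t}+x_{2,t}\le1$. Then
\[
(1-f_1)(1-f_2)\le(\alpha^*)^2(1-x_{1,t})(1-x_{2,t})\le(\alpha^*)^2(1-x/2)^2\le1-\alpha^*x.
\]
The last inequality holds at $x=0$ and at $x=1$, and hence in between by convexity. So $y_1+y_2\le f_1+f_2-f_1f_2$.

The line through $(y_1,y_2)$ in direction $(1,-1)$ meets the box $[0,f_1]\times[0,f_2]$ in a segment. Using fresh randomness, pick an endpoint $(\tilde y_1,\tilde y_2)$ of this segment with mean $(y_1,y_2)$. After renaming the neighbors, $\tilde y_1\in\{0,f_1\}$. In either case $\tilde y_2\le(1-\tilde y_1)f_2$. Hence the tuples
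\[
(1,f_1;\ 1-\tilde y_1,\,f_1-\tilde y_1,\,\tilde y_1)\qquad\text{and}\qquad(1-\tilde y_1,f_2;\ 0,\,f_2-\tilde y_2,\,\tilde y_2)
\]
are feasible, and we call $\RE$ on them in this order. Edge $(j,t)$ is matched with probability at least $\E[\tilde y_j]=y_j$.

The two possible final budget vectors differ in an admissible direction, and their mean gives node $j$ the budget $f_j-y_j$. We prepend the corresponding step to the stored walk. By Observation~\ref{obs:mix}, this restores the invariant.
\end{proof}

\section{Rounding a Single Edge}\label{sec:edge}

In this section we prove Theorem~\ref{thm:edge}. We replay the stored walk, now writing $p$ and $f$ for its \emph{current} coordinates at $t$ and $i$. Alongside it we move $p'$, $f'$ and $y$, keeping $(p,f;p',f',y)$ feasible. The new walk is the replayed walk with $(p,f)$ replaced by $(p',f')$.

\subsection{Responding to one move}

Denote the slacks in~\eqref{eq:feasible} by
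\[
\sigma_1=p-p'-y,\qquad\sigma_2=f-f'-y,\qquad\sigma_3=pf-p'f'-y.
\]
Direct substitution gives
\begin{align}
\sigma_3&=p'(1-f')-p(1-f)&&\text{if }\sigma_1=0,\label{eq:s1}\\
\sigma_3&=y\,(p+f'-1)&&\text{if }\sigma_1=\sigma_2=0.\label{eq:s12}
\end{align}
Suppose the replayed walk moves in an admissible direction $d$. Write $\dot p=d_t$ and $\dot f=d_i$, so that $\dot p\dot f\ge0$. We respond by moving $(p',f',y)$ in the direction given below, with the convention $0/0=0$. By~\eqref{eq:s12}, every feasible tuple lies in exactly one of the listed regimes.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|l|ccc}
Regime&Condition&$\dot p'$&$\dot f'$&$\dot y$\\\hline
1&$y>0,\ \sigma_1>0,\ \sigma_2>0$&$0$&$0$&$f\dot p+p\dot f$\\
2a&$y>0,\ \sigma_1=0,\ \sigma_2>0$&$\frac{(1-f)\dot p-p\dot f}{1-f'}$&$0$&$\dot p-\dot p'$\\
2b&$y>0,\ \sigma_1>0,\ \sigma_2=0$&$0$&$\frac{(1-p)\dot f-f\dot p}{1-p'}$&$\dot f-\dot f'$\\
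3&$y>0,\ \sigma_1=\sigma_2=0,\ p+f'>1$&$\dot p$&$\dot f$&$0$\\
4&$y>0,\ \sigma_1=\sigma_2=0,\ p+f'=1$&$-\dot f$&$-\dot p$&$\dot p+\dot f$\\
5&$y=0$&$(p'/p)\dot p$&$(f'/f)\dot f$&$0$
\end{tabular}
\end{center}

\begin{lem}\label{lem:response}
Move a feasible tuple by $\epsilon\cdot(\dot p,\dot f;\dot p',\dot f',\dot y)$, where $\epsilon\in\mathbb{R}$. Suppose that $(p,f)$ stays in $[0,1]^2$ and that the strict inequalities of the tuple's regime still hold weakly. Then the new tuple is feasible. If one of these inequalities has become an equality, then the new tuple is in a regime with a higher number.

Moreover, replacing $(\dot p,\dot f)$ by $(\dot p',\dot f')$ in $d$ gives an admissible direction.
\end{lem}
\begin{proof}
In each row the response preserves the equalities that define the regime. This gives the claim about regime numbers, once feasibility is known. The remaining constraints are checked as follows.
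\begin{itemize}
\item In regime 1, $\sigma_3$ grows by $\epsilon^2\dot p\dot f\ge0$, and $p',f'$ do not change.
\item In regime 2a we have $f'<f\le1$, so the response is well defined. By~\eqref{eq:s1}, $\sigma_3$ again grows by $\epsilon^2\dot p\dot f$. Also $p'(1-f')=\sigma_3+p(1-f)\ge0$, so $p'\ge0$. Regime 2b is symmetric.
\item In regimes 3 and 4, $\sigma_3\ge0$ by~\eqref{eq:s12}. Also $p'+f=p+f'\ge1$, so $p',f'\ge0$.
\item In regime 5, the bounds $0\le p'\le p$ and $0\le f'\le f$ persist. They suffice, as $y=0$.
\end{itemize}

We turn to admissibility. If $\dot p=\dot f=0$, the direction is unchanged. If both are nonzero, then $d$ has no other nonzero coordinate, and $\dot p'\dot f'\ge0$ in every row. Otherwise, by symmetry and by negating $d$, we may assume $\dot p>0=\dot f$. Every row then has either $\dot p'\ge0=\dot f'$ or $\dot p'=0\ge\dot f'$. So after negating the coordinates in $L$, one negative coordinate of $d$ is replaced by at most one negative coordinate.
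\end{proof}

\subsection{Rewriting the walk}

A response may be valid on only part of a stored segment. We therefore subdivide stored steps, in a way that agrees with their recorded outcomes.

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
We start from the given feasible tuple and process the stored steps in order.

\emph{Replaying a step.} Identify the segment $I^k$ with $[0,1]$, and let $\theta$ be the current position on it. Consider the following process, which runs while $0<\theta<1$. Let $[\theta^-,\theta^+]\subseteq[0,1]$ be the maximal interval around $\theta$ on which the current response satisfies the hypotheses of Lemma~\ref{lem:response}. These hypotheses are affine conditions, so the interval takes $O(1)$ operations to find, and $\theta^-<\theta<\theta^+$. Move to $\theta^+$ with probability $\frac{\theta-\theta^-}{\theta^+-\theta^-}$ and to $\theta^-$ otherwise, updating the tuple by the response.

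A move that does not end at $0$ or $1$ raises the regime number, so the process terminates. It is a martingale, so it ends at $1$ with probability equal to its starting position. Given the past, the stored endpoint $q^k$ has this same distribution. This remains true given our replay of the earlier steps, which used only those steps and fresh randomness.

The procedure samples this process \emph{conditioned} on ending at $q^k$. By Bayes' rule, if $q^k$ is the endpoint $1$, it moves to $\theta^+$ with probability
\[
\frac{\theta-\theta^-}{\theta^+-\theta^-}\cdot\frac{\theta^+}{\theta},
\]
and symmetrically if $q^k$ is the endpoint $0$. Averaged over $q^k$, the moves have the law of the unconditioned process. So every move has mean zero given the past and the interval $[\theta^-,\theta^+]$.

The responses are affine on each such interval. Hence the new walk and $y$ are both martingales. By Lemma~\ref{lem:response}, the new walk's directions are admissible. The regime number rises at most four times in the whole replay, so there are at most $N+4$ moves.

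\emph{Finishing.} After the replay, $(p,f)=(X_t,X_i)$, and the new walk agrees with $X$ outside $\{i,t\}$. If $p'$ and $f'$ are both positive, take a martingale step on the segment from $(0,0)$ to $(p',f')/\max\{p',f'\}$, whose direction is admissible. Now at most one coordinate is fractional, and we round it in one more step. This gives a pipage walk of at most $N+6$ steps. Its last point satisfies $X'\le X$, since $p'\le p$ and $f'\le f$ after the replay.

Consider the tuple at the end of the replay. If $p=f=1$, the finishing steps reach $(0,0)$, and we match $(i,t)$, with probability $1-\max\{p',f'\}\ge y$. Otherwise feasibility forces $y=0$. So $(i,t)$ is matched with probability at least the expected final value of $y$, which equals its initial value.

Each step is stored through the at most two coordinates that it changes, and each move takes $O(1)$ operations.
\end{proof}

\section{Applications}\label{sec:apps}

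\paragraph{Online edge coloring.} By~\cite[Section~5.1.1]{NSW}, an ODRS with rounding ratio $\alpha$ yields an online $(1/\alpha+o(1))\Delta$-edge-coloring algorithm for $n$-node bipartite multigraphs of known maximum degree $\Delta=\omega(\log n)$, under one-sided node arrivals. The ratios of~\cite{NSW} and~\cite{HLRV} give about $1.53\Delta$ and $1.47\Delta$ colors.

\begin{cor}
Such multigraphs can be edge-colored online with $1.22\Delta$ colors.
\end{cor}

\paragraph{Multi-stage stochastic matching.} Suppose that online nodes with weighted edges arrive along a random root-to-leaf path of an explicitly given scenario tree. For two stages, \cite{PSW} approximate the optimal online policy within $2\sqrt2-2$.

\begin{cor}
For any number of stages, there is a $0.82$-approximation of the optimal online policy that uses polynomially many operations in the size of the instance.
\end{cor}
\begin{proof}
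Maximize $\sum_{i,t}\Pr[t\text{ arrives}]\,w_{i,t}x_{i,t}$ over all $\mathbf{x}$ that form a fractional matching along every root-to-leaf path. For any online policy, the probabilities of matching $(i,t)$ given that $t$ arrives are feasible for this LP. So its value bounds the optimal policy's value. Now apply Theorem~\ref{thm:main} to an optimal $\mathbf{x}$ along the realized path.
\end{proof}

\section{Lower Bounds}

The following example completes the proof of Theorem~\ref{thm:edge-arrivals}.

\begin{lem}
Under edge arrivals, every ODRS has rounding ratio at most $4/5$.
\end{lem}
\begin{proof}
Let the ODRS have ratio $\gamma$. All fractions are $1/2$. First come the edges $(i_1,t)$, $(i_2,t)$, $(i,t_1)$ and $(i,t_2)$, on six distinct nodes. Let $Z$ and $Z'$ indicate that $t$ and $i$ are matched, so that $\E[Z],\E[Z']\ge\gamma$.

The number of pairs $(i_j,t_k)$ with both nodes unmatched is $(2-Z)(2-Z')\le4-\frac32(Z+Z')$. So for some fixed pair, both nodes are unmatched with probability at most $1-\frac34\gamma$. Let this pair be the last edge. Then $\gamma/2\le1-\frac34\gamma$, that is, $\gamma\le4/5$.
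\end{proof}

\section{Summary and Open Questions}

We showed that the optimal rounding ratio under node arrivals lies between $0.82$ and $2\sqrt2-2$, and that it equals the latter when online nodes have two neighbors.

\paragraph{The optimal ratio.} We conjecture that $2\sqrt2-2$ is attainable in general, but we have not proved this. Our curve $P$ is tailored to a neighbor with a large fraction that is visited first and must retain a small budget. The proof of Theorem~\ref{thm:two} avoids this loss by randomizing the retained budgets. Can that idea be combined with the two phases for arbitrary neighborhoods?

\paragraph{Other arrival models.} Where in $[3/4,4/5]$ does the optimal ratio for edge arrivals lie? Our admissible directions rely on the bipartition. Is there an analogue of Theorem~\ref{thm:edge} for general graphs?

\appendix
\section{Deferred Proof of Lemma~\ref{lem:capacity}}\label{app:capacity}

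Let $\phi=\phi(u)$ and $p=1-u$, and set
\[
A=\lambda(1-\phi),\qquad B=\lambda p,\qquad Q=AB,\qquad\eta=\lambda(1-\alpha)=\lambda-1-\ln\lambda.
\]
Then $0<B\le1\le A$ and $0.3877<\eta<0.3878$. We must show that $p-C(p)\le\eta/\lambda$.

We first claim that
\begin{equation}\label{eq:laz}
Q\le1\qquad\text{and}\qquad Q(A+B)\le2.
\end{equation}
The equation $\Gamma(\phi)=\Gamma(u)$ says that $Ae^{-A}=Be^{-B}$. If $A=B$, then both equal $1$ and~\eqref{eq:laz} holds. Otherwise let $z=(A-B)/2>0$. Then $A/B=e^{2z}$, so $A=ze^{z}/\sinh z$ and $B=ze^{-z}/\sinh z$. Hence
\[
Q=\frac{z^2}{\sinh^2z}\le1\qquad\text{and}\qquad Q(A+B)=\frac{2z^3\cosh z}{\sinh^3z}.
\]
So the claim reduces to Lazarevi\'c's inequality $\sinh^3z\ge z^3\cosh z$. This holds because $\sinh z\,(\cosh z)^{-1/3}$ vanishes at $0$ and has derivative $\frac23(\cosh z)^{2/3}+\frac13(\cosh z)^{-4/3}\ge1$, by AM--GM.

\paragraph{Case I: $A>2$.} As $Q\le1$, we have $A+B=A+Q/A\ge2+Q/2$. So~\eqref{eq:laz} gives $Q(2+Q/2)\le2$, whence $Q<0.83<\lambda\eta$. Since $C(p)\ge\phi p$,
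\[
p-C(p)\le p(1-\phi)=Q/\lambda^2<\eta/\lambda.
\]

\paragraph{Case II: $A\le2$.} Now $k=A$, and
\[
p-C(p)=\frac{Q(2-B)}{\lambda(2\lambda-Q)}.
\]
This is at most $\eta/\lambda$ exactly when $Q(2+\eta-B)\le2\lambda\eta$. Let $c=2.388>2+\eta$ and $K=1.671<2\lambda\eta$. It suffices to show that $Q\le K/(c-B)$.

Multiplying the second inequality of~\eqref{eq:laz} by $B$ gives $Q^2+QB^2\le2B$. If $Q>K/(c-B)$, it would follow that $H(B)<0$, where
\begin{align*}
H(B)&:=K^2+KB^2(c-B)-2B(c-B)^2\\
&=2.792241-11.405088\,B+13.542348\,B^2-3.671\,B^3.
\end{align*}
But $H(0.54)>0.004$, $\;|H'(0.54)|<0.01$, and $H''>5$ on $[0,1]$. So for all $B\in[0,1]$,
\[
H(B)\ge0.004-0.01\,|B-0.54|+2.5\,(B-0.54)^2>0.
\]
This contradiction proves the lemma.\qed

\begin{thebibliography}{99}
\bibitem{AS} A.~Ageev and M.~Sviridenko. Pipage rounding: A new method of constructing algorithms with proven performance guarantee. \emph{J. Comb. Optim.}, 8(3), 2004.
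\bibitem{BSVW} J.~Blikstad, O.~Svensson, R.~Vintan and D.~Wajc. Online edge coloring is (nearly) as easy as offline. In \emph{STOC}, 2024.
\bibitem{BDPSW} M.~Braverman, M.~Derakhshan, T.~Pollner, A.~Saberi and D.~Wajc. New philosopher inequalities for online Bayesian matching, via pivotal sampling. In \emph{SODA}, 2025. arXiv:2407.15285.
\bibitem{BNW} N.~Buchbinder, J.~Naor and D.~Wajc. Lossless online rounding for online bipartite matching (despite its impossibility). In \emph{SODA}, 2023. arXiv:2106.04863.
\bibitem{CVZ} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Dependent randomized rounding for matroid polytopes and applications. arXiv:0909.4348, 2009.
\bibitem{FHTZ} M.~Fahrbach, Z.~Huang, R.~Tao and M.~Zadimoghaddam. Edge-weighted online bipartite matching. In \emph{FOCS}, 2020.
\bibitem{GKPS} R.~Gandhi, S.~Khuller, S.~Parthasarathy and A.~Srinivasan. Dependent rounding and its applications to approximation algorithms. \emph{J. ACM}, 53(3), 2006.
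\bibitem{HLRV} D.~G.~Harris, G.~Z.~Li, N.~Raju and R.~Valieva. The Dirichlet mechanism for rounding with strong negative correlation, with applications. arXiv:2605.25078, 2026.
\bibitem{HO} N.~J.~A.~Harvey and N.~Olver. Pipage rounding, pessimistic estimators and matrix concentration. In \emph{SODA}, 2014. arXiv:1307.2274.
\bibitem{HPYZ} Z.~Huang, K.~Patton, P.~Yang and J.~Zhao. Online correlated exponential clocks. arXiv:2611.11133, 2026.
\bibitem{NSW} J.~Naor, A.~Srinivasan and D.~Wajc. Online dependent rounding schemes for bipartite matchings, with applications. In \emph{SODA}, 2025. arXiv:2301.08680.
\bibitem{PSW} T.~Pollner, A.~Saberi and A.~Wikum. Optimal rounding for two-stage bipartite matching. arXiv:2510.20153, 2025.
\bibitem{Sri} A.~Srinivasan. Distributions on level-sets with applications to approximation algorithms. In \emph{FOCS}, 2001.
\end{thebibliography}

\end{document}
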